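\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[DIV=11]{typearea}
\usepackage{amsmath,amssymb,amsthm,booktabs,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{reduction}[theorem]{Reduction}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\para}[1]{\smallskip\noindent\emph{#1}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\Goal}{\mathsf{Goal}}
\newcommand{\Safe}{\mathrm{Safety}}
\newcommand{\Bu}{\textrm{B\"uchi}}
\newcommand{\coBu}{\textrm{coB\"uchi}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\la}{\mathtt{a}}
\newcommand{\lb}{\mathtt{b}}
\newcommand{\lay}[1]{\mathsf{#1}}

\title{Model and Objective Separation with Unconditional Lower Bounds:
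The Product Construction is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To check a model against a specification automaton, or to compare two systems,
the standard algorithms compute a fixed point on a product. Tight lower bounds
for such polynomial-time problems have rested on unproven conjectures. We prove
lower bounds that need no conjecture and hold for all deterministic algorithms on
the word RAM. For every fixed $k\ge1$, checking a Markov decision process (MDP)
or a game of size $m$ against $k$ deterministic safety automata of size $n$ takes
time $mn^k$, up to polylogarithmic factors. In the same sense the quadratic
algorithms for simulation, for the equational alternation-free $\mu$-calculus,
and for the intersection of two tree automata are optimal. Pushdown reachability
requires time $N^{2-o(1)}$. For objectives given by automata we obtain
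unconditional separations of
(1)~graphs from MDPs and MDPs from games,
(2)~dual objectives on MDPs, and
(3)~conjunction from disjunction on games.
In each case one side takes near-linear time and the other requires time
$n^{k-o(1)}$. All lower bounds follow from one theorem: a RAM computation of
length $T$ is described by polylogarithmically many Horn rules, applied
identically at all points of a hypercube of dimension $\log T+O(\log\log T)$.
\end{abstract}

\section{Introduction}

Many algorithms in formal verification form the product of a model with a
specification, or of two models, and then search the product. Their running time
is polynomial but super-linear, and it is natural to ask whether the product can
be avoided. Chatterjee, Dvo\v{r}\'ak, Henzinger, and Loitzenbauer~\cite{CDHL16}
raised the general question of super-linear lower bounds for polynomial-time model
checking. They also introduced \emph{separations}, that is, lower bounds for one
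model or objective that exceed an upper bound for another. Their results assume
either that Boolean matrix multiplication has no subcubic combinatorial algorithm,
or the Orthogonal Vectors Conjecture, which follows from the Strong Exponential
Time Hypothesis (SETH).

Assumptions of this kind can fail. In 2026 truly subquadratic and truly subcubic
algorithms were found for 3SUM and All-Pairs Shortest Paths~\cite{AV26}, and a
subexponential algorithm for 3-SAT, which contradicts SETH, was
announced~\cite{Ant26}. In this work we prove tight super-linear lower bounds, and
separations of each kind considered in~\cite{CDHL16}, without any assumption.

\para{Models.}
We consider \emph{graphs}, \emph{MDPs}, and \emph{games}. In a graph player~1
makes all choices, in an MDP some choices are random, and in a game some are made
by an opponent. We also consider labelled transition systems, tree automata, and
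pushdown systems.

\para{Objectives.}
In~\cite{CDHL16} an objective is given by sets of target vertices. Here it is
given by deterministic automata, the usual form of a temporal specification. A
play is divided into rounds, and a finite automaton, called a \emph{monitor},
flags some of them. The \emph{safety} objective forbids flagged rounds, the
\emph{B\"uchi} objective asks for infinitely many, and the \emph{coB\"uchi}
objective allows only finitely many. Each of these is recognized by a
deterministic $\omega$-automaton of essentially the same size as the monitor. Our
lower bounds therefore also hold for general deterministic automata.

\para{Algorithmic questions.}
The input is a model with $m$ edges, a start vertex, and $k$ monitors of size $n$,
where $k$ is fixed. The question is whether player~1 can ensure the conjunction,
or the disjunction, of the $k$ objectives. In MDPs this is required with
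probability~1. Algorithms are deterministic and run on a unit-cost random-access
machine (RAM) with words of logarithmic length. They need not be combinatorial,
and their space is not restricted.

\begin{table}[t]
\centering\small
\caption{Upper and lower bounds. The lower bounds are new and unconditional;
$\tOm$ hides polylogarithmic factors.}\label{tab:bounds}
\begin{tabular}{@{}llll@{}}
\toprule
problem & upper bound & lower bound & \\
\midrule
MDP or game, one safety automaton & $O(mn)$ & $\tOm(mn)$ & Thm.~\ref{thm:mdp}\\
MDP or game, conj.\ or disj.\ of $k$ safety automata & $O(mn^k)$ & $\tOm(mn^k)$ & Thm.~\ref{thm:mdp}\\
simulation & $O(n_1n_2)$ & $\tOm(n_1n_2)$ & Thm.~\ref{thm:sim}\\
alternation-free $\mu$-calculus (equations) & $O(n_1n_2)$ & $\tOm(n_1n_2)$ & Thm.~\ref{thm:sim}\\
intersection of $k\ge2$ tree automata & $O(n^k)$ & $\tOm(n^k)$ & Thm.~\ref{thm:sim}\\
pushdown reachability & $O(N^3)$ & $N^2/2^{O(\sqrt{\log N})}$ & Thm.~\ref{thm:pds}\\
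\bottomrule
\end{tabular}
\end{table}

\para{Our results.}
Table~\ref{tab:bounds} summarizes the lower bounds.
\begin{enumerate}
\item \emph{MDPs and games.} For safety objectives the product construction is
optimal up to polylogarithmic factors. This holds already for one automaton over
three letters, and for all combinations of sizes above a polylogarithmic threshold.
\item \emph{Simulation, $\mu$-calculus, and tree automata.} The classical
algorithms for the simulation preorder~\cite{HHK95} (on sparse systems), for
alternation-free modal equation systems~\cite{CS93}, and for the intersection of
tree automata are optimal in the same sense. Bisimilarity can be decided in
near-linear time~\cite{PT87}, so simulation is strictly harder than bisimulation.
\item \emph{Pushdown systems.} Reachability in a pushdown system with $N$
transitions, equivalently Dyck reachability in a sparse graph, requires time
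$N^{2-o(1)}$.
\end{enumerate}

\begin{table}[t]
\centering\small
\caption{Unconditional separations, for every fixed $k\ge 2$.}\label{tab:sep}
\begin{tabular}{@{}lllll@{}}
\toprule
separation & easier problem & upper bound & harder problem & lower bound\\
\midrule
models & graphs, $\bigvee\Safe$ & $O(mn)$ & MDPs, $\bigvee\Safe$ & $\tOm(mn^k)$\\
models & MDPs, $\bigvee\Bu$ & $O(m^{1.5}+mn)$ & games, $\bigvee\Bu$ & $\tOm(mn^k)$\\
dual objectives & MDPs, $\bigvee\Bu$ & $O(m^{1.5}+mn)$ & MDPs, $\bigwedge\coBu$ & $\tOm(mn^k)$\\
conj.\ and disj. & games, $\bigwedge\Bu$ & $O(m^2n)$ & games, $\bigvee\Bu$ & $\tOm(mn^k)$\\
\bottomrule
\end{tabular}
\end{table}

\para{Significance of our results.}
Table~\ref{tab:sep} lists the resulting separations. The lower bounds apply
already when $m$ is polylogarithmic in $n$. Each row then compares near-linear
time with time $n^{k-o(1)}$.
\begin{enumerate}
\item \emph{Model separation.} MDPs are strictly harder than graphs for one class
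of objectives, and games are strictly harder than MDPs for another.
\item \emph{Objective separation.} On MDPs, a conjunction of coB\"uchi objectives
is strictly harder than its complement, a disjunction of B\"uchi objectives. On
games, the disjunction of B\"uchi objectives is strictly harder than their
conjunction.
\end{enumerate}

\para{Earlier unconditional bounds.}
Polynomial lower bounds can be derived from the time hierarchy by simulating
machines with games~\cite{CKS81}. Adachi, Iwata, and Kasai~\cite{AIK84} did this
for pebble games, Berkholz~\cite{Ber13} for existential $k$-pebble games, and
Swernofsky and Wehar~\cite{SW15} for the intersection of $k$ tree automata. These
bounds have the form $n^{\Omega(k)}$. They do not determine the exponent, and they
say nothing about two pebbles or two automata. The closest work is that of
Balasubramanian and Majumdar~\cite{BM26}, who recently proved a quadratic lower
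bound for pushdown reachability on multitape Turing machines. A RAM may be
polynomially faster than such a machine, so that bound does not transfer to the
model in which verification algorithms are analyzed. To our knowledge, no
unconditional super-linear RAM bound was known for the problems in
Table~\ref{tab:bounds} that have at most two parts.

\para{Remark about the scope of the bounds.}
We prove nothing about randomized algorithms beyond Remark~\ref{rem:random}. We
also do not remove the assumptions from the bounds of~\cite{CDHL16} for objectives
given by vertex sets. The positive instances of their disjunctive queries and
Rabin problems have certificates that can be checked in near-linear time. A lower
bound $N^{1+\varepsilon}$ for them would thus give a polynomially super-linear
lower bound for SAT~\cite{GS89,Sch78}.

\para{Technical contributions.}
To follow a RAM computation of length $T$, the usual game remembers a time and a
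memory address, which takes at least $2\log T$ bits. If these bits are divided
between two components, the larger has size at least $T$, and no super-linear
bound results. We show that $\log T+O(\log\log T)$ bits suffice. The time of a
memory request is turned into its address one bit at a time, and the data that do
not fit are stored at the intermediate positions.

The idea of simulating a RAM with polylogarithmic overhead by a circuit whose
evaluation order depends on the data is due to Heath, Kolesnikov, and
Ostrovsky~\cite{HKO23} and Heath~\cite{Hea23}. Our construction follows this idea.
It uses path copying~\cite{ST86} and radix routing by rank and
concentration~\cite{NS82}. What we add is a form in which the same few rules apply
at every point of a hypercube. A hypercube is the product of smaller hypercubes,
so this form can be divided among the parts of an instance with only
polylogarithmic loss.

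\para{Outline.}
Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:cube} proves
the simulation theorem and turns it into a general lower bound. We apply it to
MDPs and games in Section~\ref{sec:mdp}, to simulation and related problems in
Section~\ref{sec:sim}, and to pushdown systems in Section~\ref{sec:pds}.

\section{Preliminaries}\label{sec:prelim}

\para{Graphs, MDPs, and games.}
An \emph{arena} is a finite directed graph with $m$ edges in which every vertex
has a successor and carries a label from a finite alphabet $\Sigma\cup\{\#\}$. Some
vertices belong to player~1. In a \emph{game} the other vertices belong to
player~2, in an \emph{MDP} their successors are chosen uniformly at random, and in
a \emph{graph} there are no other vertices. A \emph{play} is an infinite path, and
a \emph{strategy} selects successors depending on the path so far. A vertex is
\emph{winning} if player~1 has a strategy from it that ensures the objective,
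against all strategies of player~2 or with probability~1, respectively. The
\emph{attractor} of a set, that is, the set of vertices from which a given player
can force a visit to it, is computable in linear time.

\para{Monitors and objectives.}
Cut the label sequence of a play at the letters $\#$. The resulting words over
$\Sigma$ that are followed by a $\#$ are the \emph{rounds} of the play. A
\emph{monitor} $A$ is a complete deterministic finite automaton over $\Sigma$, and
its size is its number of transitions. It \emph{flags} the rounds that it accepts.
The objectives $\Safe(A)$, $\Bu(A)$, and $\coBu(A)$ consist of the plays with no,
infinitely many, and finitely many flagged rounds, respectively. We write
$\bigwedge$ and $\bigvee$ for the intersection and union of objectives.

\para{Machine model.}
A RAM program is a finite list of instructions acting on memory cells that hold
non-negative integers. An instruction accesses at most three cells. It is an
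assignment of a constant, a direct or indirect copy, a conditional jump, a halting
instruction, or one of the usual arithmetic, shift, and bitwise operations. (Any
polynomial-time word operation could be added.) Initially the memory holds the
length and the bits of the input, followed by zeros. An \emph{algorithm} is a RAM
program that, on inputs of size $N$, uses only addresses and values of
$O(\log N)$ bits. Each instruction takes one step. Logarithms have base~2.

\begin{definition}\label{def:needs}
Let the instances of a problem consist of $r\ge2$ parts, where $r$ is fixed. The
problem \emph{needs time} $\tOm(n_1\cdots n_r)$ if there is a constant $c$ such
that the following holds for every algorithm that solves it. Whenever
$N=n_1\cdots n_r$ is sufficiently large and every $n_i\ge\log^cN$, there is an
instance with parts of sizes at most $n_1,\dots,n_r$ on which the algorithm takes
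at least $N/\log^cN$ steps.
\end{definition}

\subsection{Cube Systems}

We identify a point $p\in\{0,1\}^\ell$ with an integer in $[0,2^\ell)$. For
$1\le j\le\ell$ let $e_j$ be the point with value $2^{j-1}$, and let $e_0=0$.

\begin{definition}[Cube System]
A \emph{cube system} $S$ of dimension $\ell$ consists of a finite set of
predicates, among them $\Zero$ and $\Goal$, and of rules of two forms:
\[
\text{\emph{moves}}\quad P(p)\leftarrow Q(p\oplus e_j)\quad(0\le j\le\ell),
\qquad\qquad
\text{\emph{joins}}\quad P(p)\leftarrow Q(p)\wedge R(p).
\]
Every rule may be applied at every $p\in\{0,1\}^\ell$, and the only axiom is
$\Zero(0)$. The system \emph{accepts} if $\Goal(0)$ is derivable. Its size $|S|$
is $\ell$ plus the number of predicates and rules.
\end{definition}

We call $P$ the \emph{head} of the rule. For a rule $\rho$, we write $j(\rho)$ for
the index $j$ of a move and put $j(\rho)=0$ for a join. If the coordinates are
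partitioned into blocks $I_i$, then $p^i$ denotes the restriction of $p$ to $I_i$.

\section{Cube Systems and Random-Access Machines}\label{sec:cube}

In this section we prove the following theorem and derive a general lower bound
from it.

\begin{theorem}\label{thm:compile}
There are a constant $C$ and a polynomial-time algorithm that, given a RAM program
$\Pi$, a bit string $x$, and numbers $w,\ell$ in unary, outputs a cube system $S$
of dimension $\ell$ with the following property. If $\Pi$ on input $x$ halts
within $T$ steps, uses only $w$-bit integers, and $Cw(T+|x|)\le2^\ell$, then $S$
accepts if and only if $\Pi$ accepts $x$.
\end{theorem}

The proof has three steps. We first make all memory requests distinct. We then
route them through the hypercube, and finally express the routing by rules.
Throughout, $h=2^{\ell-1}$, and ``polynomial'' means polynomial in
$|\Pi|+|x|+w+\ell$.

\subsection{Computations with Distinct Requests}

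\begin{definition}[Chain]
A \emph{chain} is a sequence of bit strings $s_0,\dots,s_{h-1}$ of equal length,
specified by $s_0$ and a Boolean circuit $\delta$. Each $s_t$ has an $\ell$-bit
field $a_t$, its \emph{address}, and one \emph{accept bit}. The addresses must be
pairwise distinct, and for $t<h-1$ we require
\[
a_t\bmod h\le t\qquad\text{and}\qquad s_{t+1}=\delta(s_t,\,s_{a_t\bmod h}).
\]
The chain \emph{accepts} if some $s_t$ has accept bit~1.
\end{definition}

\begin{lemma}\label{lem:chain}
From $\Pi,x,w,\ell$ one can compute in polynomial time a chain that, under the
hypothesis of Theorem~\ref{thm:compile}, accepts if and only if $\Pi$ accepts $x$.
\end{lemma}

\begin{proof}
Prefix $\Pi$ with $|x|+1$ instructions that write the input into an empty memory,
and truncate all integers to $w$ bits. We keep the memory in a binary trie of
depth $w$. An inner node consists of two pointers, a leaf consists of a value, and
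a null pointer stands for a subtree filled with zeros.

Besides its address and accept bit, $s_t$ contains the number $t$, the program
counter, the operands and the progress of the current instruction, a pointer to
the root, a buffer for $w+1$ nodes, and a field for one new node. A node placed in
this field of $s_t$ has the pointer $t$. To read the node with pointer $t'$ in a
step $t\ge t'$, we set $a_t=t'$. A step that reads no node has $a_t=h+t$.

One memory access, whether a load or a store, is performed as follows. In $w+1$
steps we read the nodes on the path from the root to the cell into the buffer,
using blank nodes below a null pointer. In $w+1$ further steps we create new
copies of these nodes, from the leaf upwards. In each copy the pointer along the
path is redirected to the copy just created, and for a store the leaf receives the
new value. The last copy becomes the root. When $\Pi$ halts we set the accept bit
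accordingly, and all later steps read no node.

Between accesses, the nodes reachable from the root form a tree, and none of them
has been read. An access preserves this, because it replaces every node that it
reads. Hence no node is read twice, and the addresses are distinct. An instruction
takes $O(w)$ steps, so for a suitable $C$ the whole run fits into the chain. The
strings $s_t$ have polynomial length and the transition is computable in
polynomial time, which gives the circuit $\delta$.
\end{proof}

\subsection{Routing the Requests}

\begin{definition}[Network]
A \emph{network} has a finite set of \emph{layers}, and a \emph{cell} is a pair
$(X,p)$ of a layer and a point $p\in\{0,1\}^\ell$. Cells hold bit strings of a
common length, called \emph{records}. One specified cell at the point $0$ holds a
specified initial record. A \emph{transition} is a tuple $(X,Y,Z,j,f)$, where
$X,Y,Z$ are layers, $0\le j\le\ell$, and $f$ is a partial function given by a
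circuit. It has the following effect at every point $p$:
\begin{quote}
if $(X,p)$ holds $\xi$, $(Y,p)$ holds $\eta$, and $f(\xi,\eta)$ is defined, then
$(Z,p\oplus e_j)$ holds $f(\xi,\eta)$.
\end{quote}
Cells hold only the records that arise in this way. The network is
\emph{consistent} if no cell holds two different records.
\end{definition}

Transitions with a single input are obtained by taking $X=Y$. Records are padded
to the common length.

\para{Transports.}
For points $\sigma,\tau$ let $\mix_j(\sigma,\tau)$ consist of the $j$ least
significant bits of $\tau$ and the remaining bits of $\sigma$. Suppose that each
record of some layer determines its own point $\sigma$ and a target $\tau$. A
\emph{transport} moves these records through $\ell+1$ private layers. In the
$j$-th of them, for $0\le j\le\ell$, the record lies at $\mix_j(\sigma,\tau)$. Two
transitions per layer suffice: one flips the next bit when $\sigma$ and $\tau$
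differ in it, and the other keeps the point when they agree. A \emph{reverse
transport} takes a record from $\tau$ to $\sigma$ through the same points in the
opposite order, again in private layers.

\para{The route of a request.}
Fix a chain and let $t$ range over $0,\dots,h-2$. For $0\le i\le\ell$ let $u_i(t)$
be the number formed by the $i$ most significant bits of $a_t$. Let $r_i(t)$ be
the number of steps $t'<t$ with $u_i(t')=u_i(t)$, and put
\[
\pi_i(t)=u_i(t)\,2^{\ell-i}+r_i(t).
\]
Since the addresses are distinct, $r_i(t)<2^{\ell-i}$. Thus every $\pi_i$ is an
injective map into the hypercube, with $\pi_0(t)=t$ and $\pi_\ell(t)=a_t$.

For $i<\ell$ let $b_i(t)=u_{i+1}(t)\bmod2$ be the next address bit. For
$b\in\{0,1\}$ let $c_i^b(t)$ count the steps $t'<t$ with $u_i(t')=u_i(t)$ and
$b_i(t')=b$. Then $r_{i+1}(t)=c_i^b(t)$ for $b=b_i(t)$. Hence $\pi_{i+1}(t)$ can be
computed from $a_t$ and the two counts.

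\begin{lemma}[No Collisions]\label{lem:collide}
Let $0\le j\le\ell$.
\begin{itemize}
\item[(a)] If $\sigma\ne\sigma'$ are smaller than $2^\ell-1$, then
$\mix_j(\sigma,\sigma+1)\ne\mix_j(\sigma',\sigma'+1)$.
\item[(b)] If $t<t'$ and $b_i(t)=b_i(t')$, then
$\mix_j(\pi_i(t),\pi_{i+1}(t))\ne\mix_j(\pi_i(t'),\pi_{i+1}(t'))$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\mix_j(\sigma,\tau)=\mix_j(\sigma',\tau')$, then $|\sigma-\sigma'|<2^j$ and
$2^j$ divides $\tau-\tau'$. This is impossible when
$0<|\tau-\tau'|\le|\sigma-\sigma'|$, which proves~(a).

For (b), both $\pi_i(t)$ and $\pi_{i+1}(t)$ begin with the $i$ bits of $u_i(t)$.
So the two points differ unless $u_i(t)=u_i(t')$. In that case also
$u_{i+1}(t)=u_{i+1}(t')$. Now $\pi_i(t')-\pi_i(t)$ counts the steps in $[t,t')$
whose address shares its first $i$ bits with $a_t$. Likewise
$\pi_{i+1}(t')-\pi_{i+1}(t)$ counts those that share the first $i+1$ bits. The
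second number is positive and at most the first.
\end{proof}

\begin{lemma}\label{lem:network}
From a chain one can compute in polynomial time a consistent network with a layer
$\lay{State}$ whose records are exactly the pairs $(t,s_t)$ for $0\le t<h$.
\end{lemma}

\begin{proof}
Write $q_i(t)=(s_t,\pi_0(t),\dots,\pi_i(t))$. The following table gives the
layers, apart from the private layers of transports, and their intended contents.
The first two rows apply to all $t<h$ and the others to $t<h-1$.
\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
layer & point & record\\
\midrule
$\lay{State}$ & $t$ & $(t,s_t)$\\
$\lay{Store}$ & $t$ and $h+t$ & $s_t$\\
$\lay{Req}_i$ \ $(0\le i\le\ell)$ & $\pi_i(t)$ & $q_i(t)$\\
$\lay{Rank}_i$ \ $(0\le i<\ell)$ & $\pi_i(t)$ & $(q_i(t),c_i^0(t),c_i^1(t))$\\
$\lay{Prev}_i$ \ $(0\le i<\ell)$ & $\pi_i(t)+1$, if $r_i(t)<2^{\ell-i}-1$ & $(q_i(t),c_i^0(t),c_i^1(t))$\\
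$\lay{Ans}_i$ \ $(0\le i\le\ell)$ & $\pi_i(t)$ & $(q_\ell(t),s_{t+1})$\\
\bottomrule
\end{tabular}
\end{center}
Initially $(\lay{State},0)$ holds $(0,s_0)$. The transitions are as follows.
\begin{enumerate}
\item A record $(t,s_t)$ of $\lay{State}$ writes $s_t$ into $\lay{Store}$, once
with $e_0$ and once with $e_\ell$. If $t<h-1$, it also writes $q_0(t)$ into
$\lay{Req}_0$.
\item A record of $\lay{Req}_i$, $i<\ell$, reads $r_i(t)$ from the low bits of
$\pi_i(t)$. If $r_i(t)=0$, it enters $\lay{Rank}_i$ with both counts zero.
Otherwise it is combined with the record of $\lay{Prev}_i$ at the same point. That
record belongs to the last step $t^-<t$ with $u_i(t^-)=u_i(t)$, because
$\pi_i(t^-)=\pi_i(t)-1$. The counts of $t$ are those of $t^-$, with the count for
$b_i(t^-)$ increased by one. The result enters $\lay{Rank}_i$.
\item If $r_i(t)<2^{\ell-i}-1$, a transport carries the record of $\lay{Rank}_i$
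from $\pi_i(t)$ to $\pi_i(t)+1$, where it enters $\lay{Prev}_i$.
\item There are two further transports out of $\lay{Rank}_i$, one for each value
of $b_i(t)$. The appropriate one carries the record from $\pi_i(t)$ to
$\pi_{i+1}(t)$, where it enters $\lay{Req}_{i+1}$ as $q_{i+1}(t)$.
\item The record of $\lay{Req}_\ell$ at $a_t$ is combined with the record
$s_{a_t\bmod h}$ of $\lay{Store}$ at the same point. The circuit $\delta$ computes
$s_{t+1}$, and the result enters $\lay{Ans}_\ell$.
\item Two reverse transports, again selected by $b_i(t)$, lead from
$\lay{Ans}_{i+1}$ to $\lay{Ans}_i$. The record contains $\pi_i(t)$ and
$\pi_{i+1}(t)$, so it determines its route.
\item A transport carries the record of $\lay{Ans}_0$ from $t$ to $t+1$, where it
enters $\lay{State}$ as $(t+1,s_{t+1})$.
\end{enumerate}
Call a record \emph{intended} for a cell if the table places it there, or if it
passes through that cell in one of the transports just described. At most one
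record is intended for each cell. For the layers in the table this follows from
the injectivity of $\pi_i$. For the private layers it follows from
Lemma~\ref{lem:collide}(a) in items 3 and~7, and from Lemma~\ref{lem:collide}(b)
in items 4 and~6. The initial record is intended, and every transition applied to
intended records produces an intended record. Hence the network is consistent.

Conversely, all intended records arise, by induction on $t$. Once $(t,s_t)$ is
present, the request of step $t$ needs only records of $\lay{Prev}_i$ from earlier
steps and the stored string $s_{a_t\bmod h}$. The latter is present because
$a_t\bmod h\le t$. So the request completes its route and produces
$(t+1,s_{t+1})$.

There are $O(\ell^2)$ layers and transitions, and all their functions have
circuits that can be constructed in polynomial time.
\end{proof}

\subsection{From Networks to Cube Systems}

\begin{lemma}\label{lem:horn}
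From a consistent network one can compute in polynomial time a cube system with
predicates $X_{i,b}$, such that $X_{i,b}(p)$ is derivable if and only if the cell
$(X,p)$ holds a record whose $i$-th bit is $b$.
\end{lemma}

\begin{proof}
For each bit of the initial record we add the move $X_{i,b}(p)\leftarrow\Zero(p)$,
where $X$ is the initial layer and $b$ is the value of bit $i$. Consider a
transition $(X,Y,Z,j,f)$. We may assume that its circuit consists of binary NAND
gates and has one extra output that indicates whether $f$ is defined.

Each wire $g$ receives two private predicates $g_0$ and $g_1$. For input wires they
are copied from the corresponding predicates of $X$ and $Y$. A gate $g$ with inputs
$g',g''$ has the four joins $g_{1-bb'}(p)\leftarrow g'_b(p)\wedge g''_{b'}(p)$ for
$b,b'\in\{0,1\}$. A private predicate $E$ is derived at $p$ from three premises:
the extra output has value~1, one of $X_{1,0},X_{1,1}$ holds, and one of
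$Y_{1,0},Y_{1,1}$ holds. Finally, if $g$ is the $i$-th output wire, then
$Z_{i,b}(p\oplus e_j)$ is derived from $E(p)$ and $g_b(p)$. With auxiliary
predicates, all of this takes the form of moves and joins.

Whenever the transition fires, these rules derive all bits of its result. This
proves the ``if'' direction. For the other direction we use induction on
derivations. Suppose that $Z_{i,b}(p\oplus e_j)$ is derived through the above
transition. By the premises of $E(p)$ and the induction hypothesis, $(X,p)$ and
$(Y,p)$ hold records $\xi$ and $\eta$. These are unique by consistency. So all
facts about input wires that occur in the derivation agree with $(\xi,\eta)$, and
therefore so do all facts about gates. Hence $f(\xi,\eta)$ is defined and its
$i$-th bit is $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compile}]
Apply Lemmas~\ref{lem:chain}, \ref{lem:network}, and~\ref{lem:horn} in turn. Let
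$i$ be the index of the accept bit in the records of $\lay{State}$. Add the move
$\Goal(p)\leftarrow\lay{State}_{i,1}(p)$ and, for $1\le j\le\ell$, the moves
$\Goal(p)\leftarrow\Goal(p\oplus e_j)$. Then $\Goal(0)$ is derivable if and only
if the chain accepts.
\end{proof}

\subsection{Lower Bounds from Cube Systems}

The next theorem uses the diagonal argument of the time hierarchy for
RAMs~\cite{CR73}. The string $y$ will specify how the coordinates are divided.

\begin{theorem}\label{thm:diag}
There is a constant $c_0$ with the following property. For every RAM program $B$,
every sufficiently large $\ell$, and every bit string $y$ with $|y|\le\ell$, there
is a cube system $S$ of dimension $\ell$ with $|S|\le\ell^{c_0}$ such that $B$, on
input $(S,y)$, does not decide correctly whether $S$ accepts within
$2^\ell/\ell^3$ steps and with integers of $\ell^2$ bits.
\end{theorem}

\begin{proof}
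Let $D$ be the following program. On input $x=(\Pi,1^\ell,y)$ it computes the
system $S$ of Theorem~\ref{thm:compile} for $\Pi$, $x$, $w=\ell^2$, and $\ell$. It
then clears its memory, runs $B$ on $(S,y)$, and returns the opposite answer.

Consider the input $x=(D,1^\ell,y)$. For large $\ell$ the algorithm of
Theorem~\ref{thm:compile} receives an input of length $O(\ell^2)$. So its running
time and $|S|$ are at most $\ell^{c_0}$, where $c_0$ does not depend on $B$.
Suppose that $B$ decides $S$ correctly within the stated limits. Then $D$ uses
$w$-bit integers and halts after $T\le2^\ell/\ell^3+\ell^{O(1)}$ steps. For large
$\ell$ we have $Cw(T+|x|)\le2^\ell$. By Theorem~\ref{thm:compile}, $S$ accepts if
and only if $D$ accepts $x$. By construction, $D$ accepts $x$ if and only if $S$
does not accept. This is a contradiction.
\end{proof}

\begin{definition}[Splitting Reduction]
Consider a problem whose instances have $r\ge2$ parts. A \emph{splitting
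reduction} receives a cube system $S$ and a partition of its coordinates into
consecutive blocks of sizes $\ell_1,\dots,\ell_r\ge1$. In time
$|S|^{O(1)}\sum_i2^{\ell_i}$, and with integers of $O(\ell+\log|S|)$ bits, it
outputs an instance whose $i$-th part has size at most $|S|^{O(1)}2^{\ell_i}$.
Either the instance is always positive exactly when $S$ accepts, or it is always
negative exactly when $S$ accepts.
\end{definition}

\begin{lemma}\label{lem:transfer}
A problem that has a splitting reduction needs time $\tOm(n_1\cdots n_r)$.
\end{lemma}

\begin{proof}
Choose $c_1$ such that both factors $|S|^{O(1)}$ are at most $\log^{c_1}N$ whenever
$|S|\le\log^{c_0}N$ and $N$ is large. Put $c=rc_1+4$. Given $n_1,\dots,n_r$ as in
Definition~\ref{def:needs}, let
\[
\ell_i=\bigl\lfloor\log(n_i/\log^{c_1}N)\bigr\rfloor\ge1,\qquad
\ell=\ell_1+\dots+\ell_r .
\]
Then $\ell\le\log N$ and $2^\ell\ge N/(2^r\log^{rc_1}N)$. Let $y$ encode
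$(\ell_1,\dots,\ell_r)$. Let $B$ run the reduction, followed by a given algorithm
for the problem. The program $B$ is correct, and on systems of size at most
$\ell^{c_0}$ it uses integers of $O(\ell)$ bits. By Theorem~\ref{thm:diag} it takes
more than $2^\ell/\ell^3\ge N/(2^r\log^{c-1}N)$ steps on one such system. The parts
of the corresponding instance have sizes at most $n_i$. Their construction takes
$O(\sum_in_i)$ steps, which is $O(N/\log^cN)$ because $r\ge2$ and all
$n_i\ge\log^cN$. For large $N$, at least $N/\log^cN$ steps are therefore spent in
the given algorithm.
\end{proof}

\section{MDPs and Games}\label{sec:mdp}

We first prove the lower bounds of Table~\ref{tab:sep}, and then give the
algorithms that complete the separations.

\subsection{Lower Bounds}

\begin{theorem}\label{thm:mdp}
Fix $k\ge1$. Given an arena with $m$ edges and monitors $A_1,\dots,A_k$ of sizes
$n_1,\dots,n_k$, deciding whether a given vertex is winning needs time
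$\tOm(m\,n_1\cdots n_k)$ for each of the following problems:
\begin{enumerate}
\item MDPs, and also games, with the objective $\bigvee_i\Safe(A_i)$ or
$\bigwedge_i\Safe(A_i)$;
\item MDPs with the objective $\bigwedge_i\coBu(A_i)$;
\item games with the objective $\bigvee_i\Bu(A_i)$.
\end{enumerate}
The bounds hold for $\Sigma=\{\la,\lb\}$.
\end{theorem}

The reduction describes a game between \emph{Prover}, who tries to exhibit a
derivation, and \emph{Refuter}. The arena stores one block of the current point,
and each monitor stores another.

\begin{reduction}\label{red:arena}
Given a cube system and blocks $I_0,I_1,\dots,I_k$, we build the following arena
and monitors. Vertices have the label $\lb$ unless stated otherwise, and the owner
of a vertex with a single successor is irrelevant.
\begin{itemize}
\item For each predicate $P$ and each $q\in\{0,1\}^{I_0}$ there is a Prover vertex
$(P,q)$. The start vertex is $(\Goal,0)$.
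\item For each move $P(p)\leftarrow Q(p\oplus e_j)$ and each $q$ there is a path
from $(P,q)$ to $(Q,q\oplus e_j^0)$ with $j$ inner vertices, all labelled $\la$.
\item For each join $P(p)\leftarrow Q(p)\wedge R(p)$ and each $q$ there is an edge
from $(P,q)$ to a new Refuter vertex, which has edges to $(Q,q)$ and $(R,q)$.
\item There is a vertex $\mathit{end}$ labelled $\#$. Every vertex $(P,q)$ has an
edge to it, by which Prover \emph{gives up}.
\item The vertex $(\Zero,0)$ has an edge to a Refuter vertex $\mathit{test}$. For
each $1\le i\le k$ there is a path from $\mathit{test}$ to $\mathit{end}$ with $i$
inner vertices, all labelled $\la$.
\item In the \emph{single-round} arena, $\mathit{end}$ leads to a new vertex whose
only edge is a self-loop. In the \emph{repeating} arena it leads to the start
vertex.
\end{itemize}
For $1\le i\le k$, the monitors $A_i$ and $A_i'$ have the states
$(x,j)\in\{0,1\}^{I_i}\times\{0,\dots,\ell\}$ and start in $(0,0)$. The letter
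$\la$ leads to $(x,\min(j+1,\ell))$, and the letter $\lb$ leads to
$(x\oplus e_j^i,0)$. The monitor $A_i$ accepts in the states $(0,j)$ with $j\ge1$.
The monitor $A_i'$ accepts only in $(0,i)$.
\end{reduction}

\begin{lemma}\label{lem:round}
Consider a round that begins at the start vertex.
\begin{itemize}
\item[(a)] If the cube system accepts, Prover can force the round to end within a
bounded number of steps and to be flagged by every $A_i$ and by some $A_i'$.
\item[(b)] Otherwise Refuter can ensure that the round, if it ends, is flagged by
no $A_i'$ and not by every $A_i$.
\end{itemize}
\end{lemma}

\begin{proof}
When the label of a vertex $(P,q)$ has been read, $q$ and the vectors $x$ stored in
the $k$ monitors together form a point $p$. We call $P(p)$ the \emph{current fact}.
At first it is $\Goal(0)$. Traversing the edges that belong to a rule replaces the
current fact by a premise of that rule, and at a join Refuter selects the premise.

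For (a), Prover follows a fixed finite derivation of $\Goal(0)$. The current fact
eventually becomes $\Zero(0)$, and Prover moves to $\mathit{test}$. If Refuter
then selects $i$, all monitors end in $(0,i)$. So all of $A_1,\dots,A_k$ accept,
and so does $A_i'$.

For (b), Refuter keeps the current fact underivable. This is possible because every
rule for an underivable fact has an underivable premise. If Prover gives up, all
monitors end with $j=0$ and reject. If Prover moves to $\mathit{test}$, the current
fact is $\Zero(p)$ with $p^0=0$. As this fact is underivable, $p^i\ne0$ for some
$i\ge1$, and Refuter selects this $i$. Then $A_i$ and $A_i'$ reject because their
vector is not zero. Every other $A'_{i'}$ rejects because $j=i\ne i'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mdp}]
In items 1 and 2, player~1 is Refuter, and Prover's vertices are random or belong
to player~2.

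For item~1 take the single-round arena, with the objective $\bigvee_i\Safe(A_i)$
or $\bigwedge_i\Safe(A_i')$. If the system does not accept, player~1 wins surely by
Lemma~\ref{lem:round}(b). If it accepts, the strategy of Lemma~\ref{lem:round}(a)
violates both objectives within a bounded number of steps. Against any strategy of
player~1, the random choices agree with that strategy with positive probability.

For item~2 take the repeating arena and the monitors $A_i'$. If the system does not
accept, player~1 prevents all flags. Suppose that it accepts, and fix any strategy
of player~1. A vertex $(P,q)$ is visited at least once in every $\ell+3$ steps, and
it gives up with probability at least $1/m$. So every round ends almost surely.
Conditioned on the past, the random choices in a round agree with the strategy of
Lemma~\ref{lem:round}(a) with a probability bounded away from zero. Almost surely,
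therefore, some $A_i'$ flags infinitely many rounds, and the start vertex is not
winning.

For item~3 take the repeating arena and the monitors $A_i'$, and let player~1 be
Prover. If the system accepts, Prover makes every round end with a flag, so one of
the monitors flags infinitely often. Otherwise Refuter prevents all flags.

The arena has $O(|S|^2\,2^{|I_0|})$ edges, the $i$-th monitor has size
$O(\ell\,2^{|I_i|})$, and both are constructed directly from their definitions. In
all cases we thus have a splitting reduction, and Lemma~\ref{lem:transfer} applies.
\end{proof}

\subsection{Algorithms}

The \emph{product} of an arena with a monitor records the state of the monitor on
the current round and restarts the monitor after each $\#$. It has $O(mn)$ edges,
and flagged rounds correspond to visits to certain vertices. The following
propositions adapt standard algorithms to this product. As before, $k$ is fixed.

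\begin{proposition}[Safety]
On MDPs and games, the objectives $\bigwedge_i\Safe(A_i)$ and
$\bigvee_i\Safe(A_i)$ can be solved in time $O(m\,n_1\cdots n_k)$. On graphs,
$\bigvee_i\Safe(A_i)$ can be solved in time $O(m\sum_in_i)$.
\end{proposition}

\begin{proof}
Form the product with all monitors, and also record which of them have flagged a
round. The objective then forbids a set of vertices. Player~1 loses exactly on the
attractor of this set for the opponent, where in an MDP the random vertices count
as the opponent's. In a graph, some path satisfies the disjunction if and only if
some path satisfies one of its members. So the monitors can be treated separately.
\end{proof}

\begin{proposition}[Disjunctive B\"uchi on MDPs]
On MDPs, $\bigvee_i\Bu(A_i)$ can be solved in time $O(m^{1.5}+m\sum_in_i)$.
\end{proposition}

\begin{proof}
An end-component is a strongly connected set of vertices that contains an edge and
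is closed under random edges. Under any strategy, the play almost surely stays in
one maximal end-component (MEC) from some time on. Within a MEC, player~1 can reach
every vertex almost surely without leaving it~\cite{CY95}.

Call a MEC \emph{good} if it contains a path between two $\#$-vertices whose inner
labels form a word accepted by some $A_i$. The good MECs are found by a search in
the product of each MEC with each monitor, in total time $O(m\sum_in_i)$. In a good
MEC, player~1 repeatedly returns to the start of such a path and tries to follow
it. This succeeds infinitely often with probability~1. A play that eventually stays
in a MEC that is not good has only finitely many flagged rounds. Hence a vertex is
winning if and only if player~1 can reach the good MECs from it almost surely. The
MECs and this reachability set are computable in time
$O(m^{1.5})$~\cite{CH14,CDHL16}.
\end{proof}

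\begin{proposition}[Conjunctive B\"uchi on Games]
On games, $\bigwedge_i\Bu(A_i)$ can be solved in time $O(m^2\sum_in_i)$.
\end{proposition}

\begin{proof}
For a set $Z$ of $\#$-vertices, let $F_i(Z)$ be the set of $\#$-vertices from which
player~1 can force a later visit to $Z$ that completes a round flagged by $A_i$.
One attractor computation in the product with $A_i$ yields $F_i(Z)$. The greatest
fixed point $Z^*$ of the monotone map $Z\mapsto\bigcap_iF_i(Z)$ is reached after at
most $m+1$ iterations.

From $Z^*$ player~1 wins by serving the monitors in cyclic order. Conversely, let
$W$ be the set of winning $\#$-vertices. The objective does not depend on finite
prefixes, so a winning strategy visits only winning vertices. Hence
$W\subseteq F_i(W)$ for every $i$, and $W=Z^*$. A winning play contains infinitely
many $\#$-vertices, so the winning set is the attractor of $Z^*$ for player~1.
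\end{proof}

\section{Simulation, Modal Equations, and Tree Automata}\label{sec:sim}

A \emph{simulation} between two labelled transition systems is a relation with the
following property. If $s$ is related to $t$ and $s\xrightarrow{c}s'$, then
$t\xrightarrow{c}t'$ for some $t'$ to which $s'$ is related. A state $s$ is
\emph{simulated} by $t$ if some simulation relates them. A \emph{modal equation
system} defines sets of states as the least solution of equations built from
variables, atomic propositions, $\wedge$, $\vee$, and modalities. This is the
simplest case of the alternation-free $\mu$-calculus in the form used
in~\cite{CS93}. The size of a transition system or automaton is its number of
states and transitions.

\begin{theorem}\label{thm:sim}
The following problems need the stated time.
\begin{enumerate}
\item Simulation between states of two transition systems of sizes $n_1,n_2$ needs
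time $\tOm(n_1n_2)$. This holds even over two letters and with a deterministic
first system.
\item Checking a state of a transition system of size $n_1$ against a modal equation
system of length $n_2$ needs time $\tOm(n_1n_2)$.
\item For fixed $k\ge2$, deciding whether $k$ deterministic top-down tree automata
of sizes $n_1,\dots,n_k$ accept a common tree needs time $\tOm(n_1\cdots n_k)$.
\end{enumerate}
\end{theorem}

We begin with the reduction for simulation.

\begin{reduction}\label{red:sim}
Given a cube system and blocks $I_1,I_2$, we build two transition systems. Their
letters are the rules of the cube system and $\#$.
\begin{itemize}
\item The first system has the states $x\in\{0,1\}^{I_1}$. It has a transition
$x\xrightarrow{\rho}x\oplus e^1_{j(\rho)}$ for every state $x$ and rule $\rho$, and
the transition $0\xrightarrow{\#}0$.
\item The second system has the states $(P,y)$, where $P$ is a predicate and
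$y\in\{0,1\}^{I_2}$, and a state $\top$ with self-loops for all letters. If $\rho$
has head $P$, then $(P,y)\xrightarrow{\rho}(Q,y\oplus e^2_{j(\rho)})$ for each
predicate $Q$ among the premises of $\rho$. Otherwise $(P,y)\xrightarrow{\rho}\top$.
Every state except $(\Zero,0)$ has a $\#$-transition to $\top$.
\end{itemize}
\end{reduction}

\begin{lemma}\label{lem:sim}
The state $p^1$ is simulated by $(P,p^2)$ if and only if $P(p)$ is not derivable.
\end{lemma}

\begin{proof}
Relate $p^1$ to $(P,p^2)$ for all underivable facts $P(p)$, and relate every state
to $\top$. This is a simulation. A rule with head $P$ is answered by an underivable
premise, and any other rule by $\top$. The letter $\#$ is available only if $p^1=0$.
In that case $(P,p^2)\ne(\Zero,0)$, so it too is answered by $\top$.

For derivable facts we use induction on the derivation. At the axiom, the letter
$\#$ has no answer. If the last rule is $\rho$, then every answer to $\rho$ leads to
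a pair that represents one of its premises.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
We give three splitting reductions and apply Lemma~\ref{lem:transfer}.

(1) The systems of Reduction~\ref{red:sim} have sizes $O(|S|\,2^{\ell_1})$ and
$O(|S|^2\,2^{\ell_2})$. By Lemma~\ref{lem:sim}, $0$ is simulated by $(\Goal,0)$ if
and only if the cube system does not accept. To use only two letters, encode the
letters by binary words of equal length. Attach to each state a deterministic tree
that reads all but the last bit, and let the last bit perform the original
transitions. The second system then has exactly one answer to each bit before the
last. So simulation between original states is unchanged, and the sizes grow by a
factor $O(|S|)$.

(2) The transition system has the states $x\in\{0,1\}^{I_1}$ and the transitions
$x\xrightarrow{j}x\oplus e_j^1$ for $0\le j\le\ell$. An atomic proposition holds
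exactly at $0$. There is a variable $X_{P,y}$ for each predicate $P$ and each
$y\in\{0,1\}^{I_2}$. Its equation is a disjunction over the rules with head $P$. A
move contributes $\langle j\rangle X_{Q,\,y\oplus e_j^2}$, and a join contributes
$X_{Q,y}\wedge X_{R,y}$. The equation of $X_{\Zero,0}$ also contains the atomic
proposition. These equations restate the rules, so in the least solution
$p^1\in X_{P,p^2}$ if and only if $P(p)$ is derivable.

(3) The alphabet has a unary symbol for each move, a binary symbol for each join,
and one leaf symbol. The $i$-th automaton has the states $(P,x)$ with
$x\in\{0,1\}^{I_i}$ and starts in $(\Goal,0)$. In state $(P,x)$ it reads only rules
$\rho$ with head $P$, and it sends $(Q,x\oplus e^i_{j(\rho)})$ to the child for the
premise $Q$. It accepts a leaf only in $(\Zero,0)$. A tree is accepted by all $k$
automata if and only if it is a derivation of $\Goal(0)$.
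\end{proof}

\begin{remark}\label{rem:random}
The reductions also constrain randomized algorithms. Suppose that simulation on
systems of total size $N$ had a randomized $O(N^{2-\varepsilon})$-time algorithm,
where $0<\varepsilon<1$. Apply Theorem~\ref{thm:compile} with $\ell=n+O(\log n)$,
followed by Reduction~\ref{red:sim} with two equal blocks. Then every problem that
a RAM with $O(n)$-bit words solves in time $2^n$ could be solved in randomized time
$2^{(1-\varepsilon/2)n}n^{O(1)}$.
\end{remark}

\section{Pushdown Reachability}\label{sec:pds}

A \emph{pushdown system} is a directed graph in which each edge pushes a symbol,
pops a symbol, or leaves the stack unchanged. The \emph{reachability problem} asks
for a path between two given vertices that starts and ends with the empty stack.
We call such a path \emph{balanced}. For $N$ edges the problem is solvable in time
$O(N^3)$~\cite{Yan90}. The following theorem extends the quadratic bound
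of~\cite{BM26} from multitape Turing machines to RAMs, up to a factor $N^{o(1)}$.

\begin{theorem}\label{thm:pds}
For every algorithm for pushdown reachability and every sufficiently large $N$,
there is a pushdown system with two stack symbols and at most $N$ edges on which
the algorithm takes $N^2/2^{O(\sqrt{\log N})}$ steps.
\end{theorem}

We store half of a point in each endpoint of a balanced path. The difficulty lies
in the joins, since paths can only be concatenated. We overcome it with the sphere
argument of Behrend~\cite{Beh46}. The use of one matrix product to compute almost
quadratically many independent products goes back to Strassen~\cite{Str87}.

Let $\ell=2d^2$ and $b=2^d$. We read a point of the hypercube as a pair $(u,v)$ of
vectors in $\{0,\dots,b-1\}^d$, and we put $U=\{-b,\dots,2b-1\}^d$. A \emph{path
system} has binary predicates over $U$, the axiom $\Zero(0,0)$, and rules of two
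forms:
\[
P(x,y)\leftarrow Q(f(x),g(y)),\qquad\qquad P(x,z)\leftarrow Q(x,y)\wedge R(y,z).
\]
In the first form, called \emph{linear}, $f$ and $g$ are partial maps on $U$. The
second form is called a \emph{composition}.

\begin{lemma}\label{lem:path}
Every cube system $S$ of dimension $2d^2$ can be turned into a path system with
$|S|\,2^{O(d)}$ rules in which the predicates of $S$ hold for exactly the same pairs
$(u,v)$.
\end{lemma}

\begin{proof}
A move flips at most one bit of $u$ or of $v$, so it is a linear rule. For a join
$P\leftarrow Q\wedge R$ and each integer $0\le\nu\le db^2$, introduce private
predicates $Q_\nu,R_\nu,T_\nu$ and the composition
$T_\nu(x,z)\leftarrow Q_\nu(x,y)\wedge R_\nu(y,z)$. For all
$u,v\in\{0,\dots,b-1\}^d$ with $\|v\|^2=\nu$, we add
\begin{equation}\label{eq:digit}
\begin{gathered}
Q_\nu(u-v,u)\leftarrow Q(u,v),\qquad R_\nu(u,u+v)\leftarrow R(u,v),\\
P(u,v)\leftarrow T_\nu(u-v,u+v).
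\end{gathered}
\end{equation}
Taking $\nu=\|v\|^2$, these rules derive $P(u,v)$ from $Q(u,v)$ and $R(u,v)$.
Conversely, suppose that they derive $P(u,v)$, with middle vector $y=u+\Delta$ in
the composition. The premises were then $Q(y,v+\Delta)$ and $R(y,v-\Delta)$, and
$\|v+\Delta\|^2=\|v-\Delta\|^2=\|v\|^2=\nu$. Since
$\|v+\Delta\|^2+\|v-\Delta\|^2=2\|v\|^2+2\|\Delta\|^2$, we get $\Delta=0$. So the
premises were $Q(u,v)$ and $R(u,v)$.

It remains to express the three families in~\eqref{eq:digit} by linear rules. Each
has the form $H(x,y)\leftarrow H'(x',y')$, subject to the conditions
$(x_i',y_i')=\varphi(x_i,y_i)$ for all $i$ and $\sum_i\psi(x_i,y_i)=\nu$. Here
$\varphi$ is a partial function and $\psi\ge0$. Introduce private predicates
$H_{i,s}$ for $0\le i\le d$ and $0\le s\le\nu$, with the rules $H\leftarrow H_{0,0}$
and $H_{d,\nu}\leftarrow H'$. For each $1\le i\le d$, each $(\xi,\eta)$ in the domain
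of $\varphi$, and each $s\le\nu-\psi(\xi,\eta)$, add
\[
H_{i-1,s}(x,y)\leftarrow H_{i,\,s+\psi(\xi,\eta)}(f(x),g(y)).
\]
The map $f$ is defined if $x_i=\xi$, the map $g$ is defined if $y_i=\eta$, and they
replace these entries by the two components of $\varphi(\xi,\eta)$. These rules
convert the entries one at a time and check the sum. Their number per join is
polynomial in $d$ and $b$.
\end{proof}

\begin{reduction}\label{red:pds}
Given a path system, we create vertices $(P^-,x)$ and $(P^+,x)$ for all predicates
$P$ and all $x\in U$. An edge without stack operation leads from $(\Zero^-,0)$ to
$(\Zero^+,0)$. Every rule has its own stack symbols.
\begin{itemize}
\item A linear rule has one symbol. It is pushed on the edges
$(P^-,x)\to(Q^-,f(x))$ and popped on the edges $(Q^+,g(y))\to(P^+,y)$.
\item A composition $\rho$ has two symbols and additional vertices $(\rho,y)$. The
first symbol is pushed on $(P^-,x)\to(Q^-,x)$ and popped on $(Q^+,y)\to(\rho,y)$.
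The second is pushed on $(\rho,y)\to(R^-,y)$ and popped on $(R^+,z)\to(P^+,z)$.
\end{itemize}
\end{reduction}

\begin{lemma}\label{lem:pds}
There is a balanced path from $(P^-,x)$ to $(P^+,y)$ if and only if $P(x,y)$ is
derivable.
\end{lemma}

\begin{proof}
A derivation gives a path by induction. For the converse we use induction on the
length of the path. All edges leaving a vertex with superscript $+$ pop a symbol,
so the path ends as soon as it reaches such a vertex with the empty stack. If its
first edge has no stack operation, the path represents the axiom. Otherwise the
first edge pushes a symbol of some rule, and we consider the matching pop. For a
linear rule this pop ends the path, and the part in between is a balanced path for
the premise. For a composition it leads to a vertex $(\rho,y')$, whose only edge
pushes the second symbol. The pop matching that push ends the path. The two
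enclosed parts are balanced paths for the two premises, with the common middle
vector $y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pds}]
Let $|S|\le\ell^{c_0}$, and apply Lemma~\ref{lem:path} and Reduction~\ref{red:pds}.
Encode the stack symbols by binary words of equal length $O(d)$, replacing each edge
that pushes or pops by a private path. Every rule contributes $O(d\,|U|)$ edges, and
$|U|=3^d\,2^{d^2}$. So for some constant $C'$ and all large $d$, both the size of the
result and the time to construct it are at most $2^{d^2+C'd}$. By
Lemma~\ref{lem:pds}, $S$ accepts if and only if a balanced path leads from
$(\Goal^-,0)$ to $(\Goal^+,0)$.

Given $N$, take the largest $d$ with $2^{d^2+C'd}\le N$. Then
$d^2=\log N-O(\sqrt{\log N})$. Apply Theorem~\ref{thm:diag} to the reduction
followed by the given algorithm. On some instance the algorithm takes at least
$2^{2d^2}/\ell^3-O(N)=N^2/2^{O(\sqrt{\log N})}$ steps.
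\end{proof}

\section{Conclusion}

We have shown that several classical product algorithms are optimal, up to
polylogarithmic factors, among all deterministic RAM algorithms. For objectives
given by automata this yields separations of models, of dual objectives, and of
conjunction from disjunction that depend on no conjecture. Our reductions need both
existential and universal choices, so they do not apply to the product of a graph
with one word automaton. Lower bounds for that problem and for randomized algorithms
remain open, as does the gap between quadratic and cubic time for pushdown
reachability.

\end{document}
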